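\documentclass[12pt, reqno]{amsart}

\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\begin{document}

\title[Calder\'on's Commutator via Poisson Extension]{Calder\'on's Commutator via Poisson Extension on Arbitrary Manifolds and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove Calder\'on's commutator theorem for the square root of the Laplacian on every Riemannian manifold, and more generally for every symmetric diffusion operator, with a constant depending only on the Lebesgue exponent. We also prove the fractional Leibniz rule for all symmetric Markov semigroups, in a range of exponents which is sharp up to its boundary.
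\end{abstract}

\maketitle

\section{Introduction}

Commutator estimates and Leibniz rules describe how a nonlocal operator acts on a product. They are basic tools in the theory of singular integrals and in nonlinear PDE. The model result is the theorem of Calder\'on \cite{Cal}: if $\Lambda$ is the square root of the Laplacian on $\R^n$ and $a$ is Lipschitz, then
\begin{equation}\label{intro}
\|\Lambda(af)-a\Lambda f\|_{L^p}\leq C\|\nabla a\|_{L^\infty}\|f\|_{L^p},\qquad 1<p<\infty.
\end{equation}
Both sides make sense on any Riemannian manifold, so one may ask which manifolds satisfy \eqref{intro}. We show that all of them do, with $C$ depending only on $p$.

Our setting is that of diffusion operators $L=\nabla^*\nabla$, where $\nabla$ is a closed operator obeying the chain rule \cite{BH}. It contains the Laplace--Beltrami operator, the Dirichlet and Neumann Laplacians of an arbitrary open set, sub-Laplacians on Carnot groups and the Ornstein--Uhlenbeck operator on Wiener space. We assume no doubling condition, Poincar\'e inequality, curvature bound or heat kernel estimate.

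Calder\'on's theorem was extended to first order pseudodifferential operators, and hence to compact manifolds, by Coifman and Meyer \cite{CM}. In spaces of homogeneous type one can use the $T(1)$ theorem \cite{DJS} when the kernel is regular enough. For rough coefficients and Dirichlet-to-Neumann maps we refer to \cite{Shen,HZ}, and for the Dirichlet Laplacian of a smooth bounded domain and more regular $a$ to \cite{CI}. These works use the geometry of the underlying space, and their constants depend on it. Operator theory alone is not enough, since boundedness of $[A,B]$ does not imply boundedness of $[|A|,B]$ \cite{McI}. The question of whether \eqref{intro} holds on all complete manifolds is the commutator counterpart of the conjecture of Coulhon and Duong on the Riesz transform \cite{CD2}. To our knowledge it was open even for $p=2$.

The method comes from Maalaoui, Pinamonti and Speight \cite{MPS}, who developed in Carnot groups the Euclidean approach of Lenzmann and Schikorra \cite{LS}. One extends the functions involved to the upper half-space by the Poisson kernel and integrates by parts, so that the equation of the extension cancels the leading terms. What remains is controlled by square functions and Carleson measures, and the Fourier transform is never needed. In \cite{MPS}, which does not consider \eqref{intro}, this last step rests on pointwise kernel bounds. We have no such bounds, and we replace them in two ways. Proposition \ref{embedding} gives a weighted Carleson type inequality through a Bellman function, in the spirit of \cite{DV,CDKS}. Theorem \ref{para}, which is the main new step, bounds the gradient of a paraproduct in $L^1$. There we cut the Poisson extension along its own level sets. Each piece is supported on a set of controlled measure, and so is its gradient. This lets us pass from $L^r$, for some $r>1$, to $L^1$.

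We also need the Riesz transform in $L^r$ for $1<r\leq 2$. The short obstacle problem argument that gives this is, as we recall it, due to Ouyang, Spector and Stockdale \cite{OSS} in $\R^n$, and we understand that it has since been carried over to manifolds. We include a proof in Proposition \ref{riesz} and claim no novelty for it. The Riesz transform can be unbounded for $p>2$ \cite{CD1}. In contrast, our main result, Theorem \ref{main}, gives \eqref{intro} for every $1<p<\infty$.

Our second application concerns the problem of deciding when the bounded functions with $\Lambda^sf\in L^p$, $0<s<1$, form an algebra. It has been studied under progressively weaker geometric assumptions in \cite{CRT,BBR,BCF,BF}. Bernicot, Coulhon and Frey \cite{BCF} treat $p\leq 2$, and Bernicot and Frey \cite{BF} reach $sp<2$. Both assume volume doubling, a carr\'e du champ and off-diagonal bounds for the heat semigroup. Coulhon and Rogers \cite{CR} gave fractal counterexamples with $sp>2$. In Theorem \ref{leibniz} we remove all geometric assumptions in the whole range $sp<2$. We do not decide the borderline case $sp=2$.

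The paper is organized in the following way.

Section \ref{preliminaries} collects what we need about Markov semigroups, diffusion operators and the Riesz transform.

Section \ref{integral} contains the weighted integral inequality for two Poisson extensions.

Section \ref{paraproduct} is devoted to the $L^1$ bound for the gradient of a paraproduct.

Section \ref{applications} applies the extension method to Calder\'on's commutator and to the fractional Leibniz rule.

\section{Preliminaries}\label{preliminaries}

Throughout, $(M,\mu)$ is a $\sigma$-finite standard Borel measure space, functions are real valued unless stated otherwise, and $\|\cdot\|_p$ is the norm of $L^p(M,\mu)$. We write $A\lesssim B$ if $A\leq CB$ with $C$ depending only on the exponents involved. In particular $C$ never depends on the space or on the operator.

\subsection{Poisson Semigroup}

\begin{definition}
A \emph{Markov generator} is a nonnegative self-adjoint operator $L$ on $L^2$ such that $e^{-rL}$, $r>0$, preserves positivity and is a contraction on every $L^p$, $1\leq p\leq\infty$. We set
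\[
\Lambda=L^{1/2},\qquad P_t=e^{-t\Lambda},\qquad Q_t^k=(t\Lambda)^kP_t=(-t)^k\partial_t^kP_t.
\]
\end{definition}

The subordination formula
\begin{equation}\label{subord}
P_t=\frac{t}{2\sqrt{\pi}}\int_0^\infty r^{-3/2}e^{-t^2/4r}e^{-rL}\dd r
\end{equation}
shows that $P_t$ is a positive contraction on $L^p$, $1\leq p\leq \infty$. Differentiating it shows that $t\mapsto P_t$ is smooth in operator norm for $t>0$, and that
\begin{equation}\label{analytic}
\|Q_t^kf\|_p\lesssim\|f\|_p,\qquad 1\leq p\leq\infty,\quad k=1,2,3.
\end{equation}
The \emph{Poisson extension} $F_t=P_tf$ solves $\partial_t^2F=LF$. A subscript $t$ always denotes the value at height $t$, never a derivative. For a family $v=(v_t)_{t>0}$ we put
\[
\|v\|_{p,q}=\Big\|\Big(\int_0^\infty|v_t|^q\frac{\dd t}{t}\Big)^{\frac1q}\Big\|_p.
\]

We use the following classical facts. The first two are due to Stein \cite{St}; see \cite{Cow,CDMY} for this generality. The third follows from \eqref{subord} and the Hopf--Dunford--Schwartz maximal ergodic theorem \cite[VIII.7]{DS}. Suprema are taken over rational times.

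\begin{theorem}\label{stein}
Let $L$ be a Markov generator, $1<p<\infty$ and $b,c>0$. Then:
\begin{enumerate}
\item $\|(t\Lambda)^bP_{ct}f\|_{p,2}\lesssim\|f\|_p$;
\item $\|\sup_{r>0}|e^{-rL}f|\|_p\lesssim\|f\|_p$;
\item $\mu\{\sup_{t>0}P_t|f|>\lambda\}\lesssim\lambda^{-1}\|f\|_1$ for every $\lambda>0$.
\end{enumerate}
\end{theorem}

By duality and scaling, (1) gives, uniformly in $\tau>0$,
\begin{equation}\label{dualLP}
\Big\|\int_0^\infty Q^k_{\tau t}v_t\frac{\dd t}{t}\Big\|_p\lesssim\|v\|_{p,2},\qquad 1<p<\infty,\quad k=1,2,3.
\end{equation}
If $c>0$ and $T_t$ denotes either $P_{ct}$ or $e^{-ct^2L}$, then (2) gives, uniformly in $c$,
\begin{equation}\label{vector}
\|T_tv_t\|_{p,q}\lesssim\|v\|_{p,q},\qquad 1<p,q<\infty.
\end{equation}
Indeed, for $p\geq q$ we use $|T_tv_t|^q\leq T_t|v_t|^q$, test against a nonnegative $h\in L^{(p/q)'}$ and bound $T_th$ by the maximal function of $h$. The case $p<q$ follows by duality.

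\subsection{Diffusion Operators}

\begin{definition}
Let $\HH$ be a separable Hilbert space and let $\nabla\colon\cF\to L^2(M;\HH)$ be a closed operator with dense domain $\cF\subset L^2$. Assume the following \emph{chain rule}. Whenever $u=(u_1,\dots,u_k)\in\cF^k$ and $\Phi\in C^1(\R^k)$ has bounded gradient and $\Phi(0)=0$, we have
\[
\Phi(u)\in\cF\qquad\text{and}\qquad\nabla\Phi(u)=\sum_{i=1}^k\partial_i\Phi(u)\nabla u_i.
\]
Then we call $L=\nabla^*\nabla$ a \emph{diffusion operator}.

A function $a\in L^\infty$ is \emph{Lipschitz} if there is $\nabla a\in L^\infty(M;\HH)$ such that $au\in\cF$ and $\nabla(au)=a\nabla u+u\nabla a$ for all $u\in\cF$.
\end{definition}

By the chain rule $\|\nabla u\|_2^2$ is a Dirichlet form, so $L$ is a Markov generator \cite{BH}. The domain of $\Lambda$ is $\cF$, and $\|\Lambda u\|_2=\|\nabla u\|_2$. The space $\cF\cap L^\infty$ is an algebra on which $\nabla$ obeys the product rule. The gradient is also local:
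\begin{equation}\label{local}
\nabla u=0\quad\text{a.e. on }\{u=0\},\qquad u\in\cF.
\end{equation}
To see this, note that $u_n=u-n^{-1}\tanh(nu)\to u$ and $\nabla u_n=\tanh^2(nu)\nabla u\to\one_{\{u\neq0\}}\nabla u$ in $L^2$, and use that $\nabla$ is closed.

\begin{remark}
On a Riemannian manifold we take $\cF=H^1_0(M)$ and trivialize the tangent bundle measurably. Every bounded function which is Lipschitz for the Riemannian distance is then Lipschitz in the above sense. The choices $\cF=H^1_0(\Omega)$ and $\cF=H^1(\Omega)$ give the Dirichlet and Neumann Laplacians of an open set $\Omega$. The horizontal gradient gives the sub-Laplacian of a Carnot group, and the Malliavin derivative gives the Ornstein--Uhlenbeck operator.
\end{remark}

\subsection{Riesz Transform}

The next proof combines the idea of \cite{OSS} with a penalization as in \cite{BS}.

\begin{proposition}\label{riesz}
Let $L$ be a diffusion operator and $1<r\leq2$. Then $\|\nabla H\|_r\lesssim\|\Lambda H\|_r$ for all $H\in\cF$.
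\end{proposition}

\begin{proof}
For $\varepsilon>0$ the operator $R_\varepsilon=\nabla(\Lambda+\varepsilon)^{-1}$ is a contraction on $L^2$. We show that it is of weak type $(1,1)$. Fix $f\in L^1\cap L^2$ and $\lambda>0$, and put $\pi_n(x)=\max\{-\lambda,\min\{\lambda,nx\}\}$. The map
\[
u\mapsto(\Lambda+\varepsilon+n)^{-1}\big(f+nu-\pi_n(u)\big)
\]
is a contraction of $L^1\cap L^2$ with ratio $n/(n+\varepsilon)$. Let $u_n$ be its fixed point and $w_n=\pi_n(u_n)$, so that $(\Lambda+\varepsilon)u_n+w_n=f$. Since $|nu_n-w_n|=n|u_n|-|w_n|$, we have
\[
(n+\varepsilon)\|u_n\|_1\leq\|f\|_1+n\|u_n\|_1-\|w_n\|_1.
\]
Hence $\|w_n\|_1\leq\|f\|_1$ and $\|w_n\|_2^2\leq\lambda\|f\|_1$.

Put $v_n=u_n-w_n/n$. Where $v_n\neq0$ we have $w_n=\lambda\,\mathrm{sgn}\,v_n$. Therefore $\mu\{v_n\neq0\}\leq\|f\|_1/\lambda$ and $(w_n-w_m)(v_n-v_m)\geq0$. It follows that
\[
\varepsilon\|u_n-u_m\|_2^2\leq-\langle w_n-w_m,u_n-u_m\rangle\leq-\Big\langle w_n-w_m,\frac{w_n}{n}-\frac{w_m}{m}\Big\rangle\to0
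\]
as $n,m\to\infty$. So $u_n$ and $v_n$ converge in $L^2$ to some $u$, and $\mu\{u\neq0\}\leq\|f\|_1/\lambda$ by Fatou's lemma. If $w$ is a weak limit point of $w_n$, then $u=(\Lambda+\varepsilon)^{-1}(f-w)$, that is $R_\varepsilon f=\nabla u+R_\varepsilon w$. By \eqref{local},
\[
\mu\{|R_\varepsilon f|>\lambda\}\leq\mu\{u\neq0\}+\lambda^{-2}\|w\|_2^2\leq2\lambda^{-1}\|f\|_1.
\]
Marcinkiewicz interpolation gives $\|R_\varepsilon f\|_r\lesssim\|f\|_r$ for $f\in L^r\cap L^2$. Finally $R_\varepsilon\Lambda H\to\nabla H$ in $L^2$ as $\varepsilon\to0$, and we conclude by Fatou's lemma.
\end{proof}

\section{Integral Inequalities via Poisson Extension}\label{integral}

In this section and the next, $L$ is a diffusion operator. We fix $\theta\in(0,1)$, sets $E_1,E_2$ of finite positive measure, and functions $f,g$ with
\[
0\leq f\leq\one_{E_1},\qquad 0\leq g\leq\one_{E_2}.
\]
We write
\[
A=\mu(E_1)^\theta\mu(E_2)^{1-\theta},\qquad\delta=\frac{1-\theta}{2},\qquad Du=(\partial_tu,\nabla u).
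\]
Double integrals are taken over $(0,\infty)\times M$ with respect to $\dd t\dd\mu$.

If $U$ is a nonnegative Poisson extension, then $DU=0$ a.e. on $\{U=0\}$. For $\nabla U$ this is \eqref{local}. For $\partial_tU$ it holds because the two one-sided difference quotients have opposite signs there. Expressions such as $|DU|^2/U^2$ are taken to be zero on $\{U=0\}$.

\begin{proposition}\label{embedding}
Let $\frac12\leq\sigma\leq2$, $U_t=P_tf$ and $V_t=P_{\sigma t}g$. Then
\[
\iint t\,U^{1-\delta}V\Big(\frac{|DU|^2}{U^2}+\frac{|DV|^2}{V^2}\Big)\lesssim A.
\]
\end{proposition}

\begin{proof}
Choose $b\in(1,2)$ and $\epsilon\in(0,1)$, depending only on $\theta$, such that
\begin{equation}\label{exponents}
b\theta+\epsilon\leq1-\delta,\qquad b(1-\theta)+\epsilon\leq1.
\end{equation}
This is possible since $\theta<1-\delta$. We first prove that
\begin{equation}\label{half}
\iint t\Big(U^\epsilon V^b\frac{|DU|^2}{U^2}+V^b\frac{|DV|^2}{V^2}\Big)\lesssim\mu(E_2).
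\end{equation}
For $0<\nu<1$ and $x,y\in[0,1]$ let
\[
\psi(x)=(x+\nu)^\epsilon,\qquad\Psi(y)=(y+\nu)^b-\nu^b-b\nu^{b-1}y,
\]
and
\[
\Phi(x,y)=(K-\psi(x))\Psi(y),
\]
where $K>3$ will be chosen shortly. We have $\psi\leq2$, $\psi''<0$, $(\psi')^2\lesssim|\psi''|$, $0\leq\Psi(y)\leq y^b$ and $(\Psi')^2\lesssim\Psi\Psi''$. For the last inequality we scale to $\nu=1$, and note that $(\Psi')^2/(\Psi\Psi'')$ is continuous on $(0,\infty)$ with finite limits at both ends. Since
\[
\Phi_{xx}=|\psi''|\Psi,\qquad\Phi_{yy}\geq(K-2)\Psi'',\qquad\Phi_{xy}=-\psi'\Psi',
\]
we can fix $K$, independently of $\nu$, such that $100\,\Phi_{xy}^2\leq\Phi_{xx}\Phi_{yy}$.

Let $\phi(t)=\int\Phi(U_t,V_t)\dd\mu$, so that $0\leq\phi\leq K\mu(E_2)$. The function $\Phi$ and its first derivatives vanish at the origin. Hence $\phi$ is smooth, and $\Phi_x(U,V)$ and $\Phi_y(U,V)$ belong to $\cF$. Using $\partial_t^2U=LU$ and $\partial_t^2V=\sigma^2LV$ and integrating by parts, we get
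\begin{align*}
\phi''&=\int\Big[\Phi_{xx}|DU|^2+\Phi_{yy}\big(|\partial_tV|^2+\sigma^2|\nabla V|^2\big)\\
&\qquad\qquad+\Phi_{xy}\big(2\,\partial_tU\partial_tV+(1+\sigma^2)\nabla U\cdot\nabla V\big)\Big]\dd\mu\\
&\geq\int\Big[\Phi_{xx}|DU|^2+\tfrac14\Phi_{yy}|DV|^2-5|\Phi_{xy}||DU||DV|\Big]\dd\mu\\
&\geq\int\Big[\tfrac12\Phi_{xx}|DU|^2+\tfrac18\Phi_{yy}|DV|^2\Big]\dd\mu.
\end{align*}
Thus $\phi$ is convex and bounded, and so it is nonincreasing. For $0<t_0<t_1$ this gives
\[
\int_{t_0}^{t_1}(t-t_0)\phi''\dd t=(t_1-t_0)\phi'(t_1)-\phi(t_1)+\phi(t_0)\leq K\mu(E_2).
\]
Letting $t_0\to0$, $t_1\to\infty$ and then $\nu\to0$, we obtain \eqref{half} from Fatou's lemma.

Exchanging the roles of $U$ and $V$, after the substitution $t\mapsto t/\sigma$, we also have
\begin{equation}\label{otherhalf}
\iint t\Big(U^b\frac{|DU|^2}{U^2}+U^bV^\epsilon\frac{|DV|^2}{V^2}\Big)\lesssim\mu(E_1).
\end{equation}
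H\"older's inequality between \eqref{otherhalf} and \eqref{half} yields
\[
\iint t\,U^{b\theta+\epsilon(1-\theta)}V^{b(1-\theta)}\frac{|DU|^2}{U^2}+\iint t\,U^{b\theta}V^{\epsilon\theta+b(1-\theta)}\frac{|DV|^2}{V^2}\lesssim A.
\]
The result follows from \eqref{exponents}, because $0\leq U,V\leq1$.
\end{proof}

\begin{corollary}\label{easyterms}
For $\sigma\in\{\frac12,2\}$ we have
\[
\iint|\nabla P_tf|\,|P_tg-P_{\sigma t}g|\lesssim A.
\]
\end{corollary}

\begin{proof}
Put $V^\rho_t=P_{\rho t}g$. Then $|P_tg-P_{\sigma t}g|\leq\int_{1/2}^2t|\partial_tV^\rho|\,\rho^{-1}\dd\rho$. For each $\rho$ we use
\[
|DU||DV^\rho|\leq UV^\rho\Big(\frac{|DU|^2}{U^2}+\frac{|DV^\rho|^2}{(V^\rho)^2}\Big)
\]
and Proposition \ref{embedding}.
\end{proof}

\section{Paraproduct Bounds}\label{paraproduct}

Let $F_t=P_tf$, $G_t=P_tg$ and $\gamma_t=G_t-G_{2t}$. Fix $\eta\in C_c^\infty(0,\infty)$ with $|t^k\eta^{(k)}(t)|\leq1$ for $k=0,1,2$, and consider the paraproduct
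\[
H(f,g)=\int_0^\infty\eta(t)F_t\gamma_t\dd t\in\cF.
\]

\begin{theorem}\label{para}
We have $\|\nabla H(f,g)\|_1\lesssim A$, uniformly in $\eta$.
\end{theorem}

Proposition \ref{riesz} is false for $r=1$, so it cannot be applied to $H(f,g)$ directly. We first split $H(f,g)$ according to the size of $F$.

Fix a smooth $\varphi\geq0$, supported in $[1,4]$, with $\sum_{j\in\mathbb{Z}}\varphi(2^jx)=1$ for $x>0$. For $\lambda=2^{-j}$, $j\geq1$, let $\chi_\lambda(x)=\int_0^x\varphi(y/\lambda)\dd y$. Then $\sum_\lambda\chi_\lambda(x)=x$ on $[0,1]$, and
\begin{equation}\label{chi}
0\leq\chi_\lambda\leq3\lambda\one_{(\lambda,\infty)},\qquad|\chi_\lambda'|+\lambda|\chi_\lambda''|\lesssim\one_{[\lambda,4\lambda]}.
\end{equation}
For fixed $\lambda$ we set
\[
u_t=\chi_\lambda(F_t)\gamma_t,\qquad H_\lambda=\int_0^\infty\eta(t)u_t\dd t,\qquad O_\lambda=\Big\{\sup_{t>0}F_t>\lambda\Big\}.
\]
The map $t\mapsto u_t$ is smooth with values in $L^2$ and continuous with values in $\cF$. By \eqref{chi} and Theorem \ref{stein}(3),
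\begin{equation}\label{support}
H_\lambda=0\quad\text{a.e. outside }O_\lambda,\qquad\mu(O_\lambda)\lesssim\frac{\mu(E_1)}{\lambda}.
\end{equation}

\begin{lemma}\label{equation}
For all $t>0$ and $w\in\cF\cap L^\infty$ we have
\begin{equation}\label{weak}
\int\nabla u_t\cdot\nabla w\dd\mu=\int\big(\partial_t^2u_t+3\chi_\lambda(F_t)LG_{2t}-B_t\big)w\dd\mu,
\end{equation}
where
\[
B=\chi_\lambda''(F)\gamma|DF|^2+2\chi_\lambda'(F)DF\cdot D\gamma.
\]
Moreover $\iint t|B|\lesssim\lambda^\delta A$.
\end{lemma}

\begin{proof}
Write $\chi,\chi',\chi''$ for the values of $\chi_\lambda$ and its derivatives at $F$. We test $LF$ against $\chi'\gamma w$ and $L\gamma$ against $\chi w$, both of which lie in $\cF$. This gives
\[
\int\nabla u\cdot\nabla w\dd\mu=\int\big(\chi'\gamma LF+\chi L\gamma-\chi''\gamma|\nabla F|^2-2\chi'\nabla F\cdot\nabla\gamma\big)w\dd\mu.
\]
On the other hand,
\[
\partial_t^2u=\chi'\gamma\,\partial_t^2F+\chi\,\partial_t^2\gamma+\chi''\gamma|\partial_tF|^2+2\chi'\partial_tF\partial_t\gamma.
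\]
Since $\partial_t^2F=LF$ and $L\gamma_t-\partial_t^2\gamma_t=3LG_{2t}$, subtraction gives \eqref{weak}.

The function $B$ vanishes unless $\lambda\leq F\leq4\lambda$. On that set $|\chi''|\lesssim1/F$ and $1\lesssim(\lambda/F)^\delta$. With $V^\sigma_t=P_{\sigma t}g$ we have $\gamma=V^1-V^2$, and therefore
\[
|B|\lesssim\lambda^\delta\sum_{\sigma=1,2}F^{1-\delta}V^\sigma\Big(\frac{|DF|^2}{F^2}+\frac{|DV^\sigma|^2}{(V^\sigma)^2}\Big).
\]
It remains to apply Proposition \ref{embedding}.
\end{proof}

Define $\rho$ and $r$, with $1<r<\rho\leq2$, by
\[
\rho=\min\Big\{2,\frac{1}{1-\theta}\Big\},\qquad\frac1r=\frac34+\frac{1}{4\rho}.
\]
It is convenient to use the normalized norms
\[
\|v\|_{(q)}=\Big(\frac{\mu(E_1)}{\lambda}\Big)^{1-\frac1q}\|v\|_q.
\]
By H\"older's inequality they satisfy
\begin{equation}\label{holder}
\|v\|_{(r)}\leq\|v\|_1^{3/4}\|v\|_{(\rho)}^{1/4}.
\end{equation}

\begin{lemma}\label{piece}
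We have $\|\Lambda H_\lambda\|_{(r)}\lesssim\lambda^\delta A$.
\end{lemma}

\begin{proof}
For $z\geq 0$ and $t>0$ we have $z=\int_0^\infty\tau t^2z^3e^{-\tau tz}\dd\tau$. By the spectral theorem,
\begin{equation}\label{Stau}
\Lambda H_\lambda=\int_0^\infty S_\tau\dd\tau,\qquad S_\tau=\frac{1}{\tau^2}\int_0^\infty\eta(t)\,Q^3_{\tau t}u_t\frac{\dd t}{t},
\end{equation}
where the integral in $\tau$ converges in $L^2$ as an improper integral.

We now find a second expression for $S_\tau$. Note that $\tau^{-2}t^{-1}Q^3_{\tau t}=tLQ^1_{\tau t}$. For $h\in L^2\cap L^\infty$ we may take $w=Q^1_{\tau t}h$ in \eqref{weak}, by \eqref{analytic}. Hence
\[
S_\tau=\int_0^\infty\eta(t)\,t\,Q^1_{\tau t}\big(\partial_t^2u_t+3\chi_\lambda(F_t)LG_{2t}-B_t\big)\dd t.
\]
The identity $t\partial_tQ^k_{\tau t}=kQ^k_{\tau t}-Q^{k+1}_{\tau t}$ shows that
\[
t\,\partial_t^2\big(\eta(t)\,t\,Q^1_{\tau t}\big)=\sum_{k=1}^3c_k(t)Q^k_{\tau t},
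\]
with compactly supported functions $c_k$ bounded by an absolute constant. Integrating by parts twice in $t$, we obtain $S_\tau=S'_\tau-S''_\tau$, where
\begin{align*}
S'_\tau&=\sum_{k=1}^3\int_0^\infty c_k\,Q^k_{\tau t}u_t\frac{\dd t}{t}+\frac34\int_0^\infty\eta\,Q^1_{\tau t}\big(\chi_\lambda(F_t)Q^2_{2t}g\big)\frac{\dd t}{t},\\
S''_\tau&=\int_0^\infty\eta\,t\,Q^1_{\tau t}B_t\dd t.
\end{align*}

Let $\cG=\sum_{k=1}^2\big(\int_0^\infty|Q^k_tg|^2\frac{\dd t}{t}\big)^{1/2}$. Since $\gamma_t=\int_1^2Q^1_{\sigma t}g\,\frac{\dd\sigma}{\sigma}$, Minkowski's inequality and \eqref{chi} give
\[
\Big(\int_0^\infty\big(|u_t|^2+|\chi_\lambda(F_t)Q^2_{2t}g|^2\big)\frac{\dd t}{t}\Big)^{\frac12}\lesssim\lambda\one_{O_\lambda}\cG.
\]
For $q\in\{r,\rho\}$, H\"older's inequality, \eqref{support} and Theorem \ref{stein}(1) yield
\[
\|\lambda\one_{O_\lambda}\cG\|_{(q)}\lesssim\lambda\Big(\frac{\mu(E_1)}{\lambda}\Big)^{\theta}\|\cG\|_{\frac{1}{1-\theta}}\lesssim\lambda^{1-\theta}A\leq\lambda^\delta A.
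\]
Therefore, by \eqref{dualLP},
\begin{equation}\label{Lq}
\|S_\tau\|_{(q)}\lesssim\tau^{-2}\lambda^\delta A,\qquad\|S'_\tau\|_{(q)}\lesssim\lambda^\delta A,\qquad q\in\{r,\rho\}.
\end{equation}

Now let $\tau\leq1$. Since $S''_\tau=S'_\tau-S_\tau$, \eqref{Lq} gives $\|S''_\tau\|_{(\rho)}\lesssim\tau^{-2}\lambda^\delta A$. By \eqref{analytic} and Lemma \ref{equation} we also have $\|S''_\tau\|_1\lesssim\lambda^\delta A$. So \eqref{holder} gives $\|S''_\tau\|_{(r)}\lesssim\tau^{-1/2}\lambda^\delta A$. Together with \eqref{Lq}, this shows that for all $\tau>0$
\[
\|S_\tau\|_{(r)}\lesssim\min\{\tau^{-1/2},\tau^{-2}\}\,\lambda^\delta A.
\]
The right-hand side is integrable in $\tau$, and the lemma follows from \eqref{Stau}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{para}]
By \eqref{support} and \eqref{local}, $\nabla H_\lambda$ vanishes a.e. outside $O_\lambda$. H\"older's inequality, Proposition \ref{riesz} and Lemma \ref{piece} give
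\[
\|\nabla H_\lambda\|_1\leq\mu(O_\lambda)^{1-\frac1r}\|\nabla H_\lambda\|_r\lesssim\|\Lambda H_\lambda\|_{(r)}\lesssim\lambda^\delta A.
\]
The partial sums of $\sum_\lambda\chi_\lambda'$ take values in $[0,1]$ and converge to $1$ on $(0,1]$. By \eqref{local} and dominated convergence, $\nabla H(f,g)=\sum_\lambda\nabla H_\lambda$ in $L^2$. Summing over $\lambda=2^{-j}$, $j\geq1$, finishes the proof.
\end{proof}

\section{Applications}\label{applications}

\subsection{Calder\'on's Commutator}

If $a$ is Lipschitz, then $[\Lambda,a]f=\Lambda(af)-a\Lambda f$ defines a bounded operator from $\cF$, with its graph norm, to $L^2$.

\begin{theorem}\label{main}
For every $1<p<\infty$ there is a constant $C_p$, depending only on $p$, with the following property. If $L$ is a diffusion operator, $\Lambda=L^{1/2}$ and $a$ is Lipschitz, then
\[
\|[\Lambda,a]f\|_p\leq C_p\|\nabla a\|_\infty\|f\|_p\qquad\text{for all }f\in\cF\cap L^p.
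\]
\end{theorem}

\begin{proof}
Put $T=[\Lambda,a]$. For $f,g\in L^2$ with Poisson extensions $F,G$, let
\[
\beta(t)=\langle TF_t,G_t\rangle=\int a\,(F_t\Lambda G_t-G_t\Lambda F_t)\dd\mu.
\]
When we differentiate in $t$, the terms $\Lambda F\,\Lambda G$ cancel. When we then integrate by parts, the terms $a\nabla F\cdot\nabla G$ cancel. What is left is
\begin{equation}\label{betaprime}
\beta'(t)=\int a\,(G_tLF_t-F_tLG_t)\dd\mu=-\int\nabla a\cdot J_t\dd\mu,
\end{equation}
where $J=F\nabla G-G\nabla F$.

Fix a smooth nondecreasing function $\zeta$ with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. For $n\geq2$ let $\eta(t)=\zeta(nt)-\zeta(t/n)$. Up to an absolute factor, $\eta$ is a cutoff of the type considered in Section \ref{paraproduct}. Define
\[
T_n=\int_0^\infty\eta'(t)\big(2P_tTP_t-P_{2t}TP_{2t}\big)\dd t.
\]
Since $\|P_tTP_t\|_{L^2\to L^2}\lesssim\|a\|_\infty/t$, the operator $T_n$ is bounded on $L^2$. For $f\in\cF$ we have $P_tTP_tf\to Tf$ as $t\to0$, and hence $T_nf\to Tf$ in $L^2$. By Fatou's lemma it suffices to prove the estimate for $T_n$, uniformly in $n$.

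By \eqref{betaprime},
\begin{equation}\label{Tn}
\langle T_nf,g\rangle=2\int\nabla a\cdot\Big(\int_0^\infty\eta(t)(J_t-J_{2t})\dd t\Big)\dd\mu.
\end{equation}
Now take $f=\one_{E_1}$, $g=\one_{E_2}$ and $\theta\in(0,1)$ as in Section \ref{integral}. With $\gamma_t=G_t-G_{2t}$ we have
\[
F_t\nabla G_t-F_{2t}\nabla G_{2t}=\nabla(F_t\gamma_t)-\gamma_t\nabla F_t+(F_t-F_{2t})\nabla G_{2t}.
\]
We multiply by $\eta$, integrate in $t$ and take the norm in $L^1$. The first term gives $\|\nabla H(f,g)\|_1$, which is $\lesssim A$ by Theorem \ref{para}. The second is $\lesssim A$ by Corollary \ref{easyterms} with $\sigma=2$. For the third we substitute $t\mapsto t/2$ and use Corollary \ref{easyterms} with $\sigma=\frac12$, after exchanging $(f,E_1,\theta)$ and $(g,E_2,1-\theta)$. This exchange does not alter $A$, so it also takes care of the part of $J$ coming from $G\nabla F$. Thus \eqref{Tn} gives
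\[
|\langle T_n\one_{E_1},\one_{E_2}\rangle|\lesssim\|\nabla a\|_\infty\,\mu(E_1)^\theta\mu(E_2)^{1-\theta}.
\]

Choosing $E_2=\{\pm T_n\one_{E_1}>\lambda\}$, we see that $T_n$ is of restricted weak type $(1/\theta,1/\theta)$. The constant is $\lesssim\|\nabla a\|_\infty$, and this holds for every $\theta\in(0,1)$. The interpolation theorem of Stein and Weiss \cite{SW} gives $\|T_nf\|_p\lesssim\|\nabla a\|_\infty\|f\|_p$ for simple $f$ and $1<p<\infty$. Since $T_n$ is continuous on $L^2$, this extends to $f\in L^2\cap L^p$.
\end{proof}

\begin{remark}
On a manifold the boundedness of $a$ is no restriction. For $f,g\in C_c^\infty(M)$ the quantity $\langle af,\Lambda g\rangle-\langle\Lambda f,ag\rangle$ does not change if $a$ is truncated at a high level. So Theorem \ref{main} applies to this bilinear form for every $a$ with bounded gradient, for instance a distance function.
\end{remark}

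On $L^2$ the estimate can be reversed, so the commutator detects the Lipschitz constant up to an absolute factor. It also controls the half-wave group.

\begin{corollary}
Let $L$ be a diffusion operator and let $a$ be Lipschitz. Then
\[
\|\nabla a\|_\infty\leq\|[\Lambda,a]\|_{L^2\to L^2}\leq C_2\|\nabla a\|_\infty,
\]
and $\|[e^{it\Lambda},a]\|_{L^2\to L^2}\leq C_2|t|\,\|\nabla a\|_\infty$ for all $t\in\R$.
\end{corollary}

\begin{proof}
We complexify and let $N$ be the norm of $T=[\Lambda,a]$. Multiplication by $a$ is bounded on $\cF$. Hence, for $f\in\cF$ and $\tau>0$, the exponential series gives $e^{i\tau a}f\in\cF$ and $\nabla(e^{i\tau a}f)=e^{i\tau a}(\nabla f+i\tau f\nabla a)$. The derivative in $\tau$ of $e^{-i\tau a}\Lambda e^{i\tau a}f$ is $ie^{-i\tau a}Te^{i\tau a}f$. Therefore
\[
\|\nabla f+i\tau f\nabla a\|_2=\|\Lambda(e^{i\tau a}f)\|_2\leq\|\Lambda f\|_2+\tau N\|f\|_2.
\]
Letting $\tau\to\infty$ we get $\|f\nabla a\|_2\leq N\|f\|_2$, and so $\|\nabla a\|_\infty\leq N$. The last assertion follows from $[e^{it\Lambda},a]=i\int_0^te^{i\sigma\Lambda}Te^{i(t-\sigma)\Lambda}\dd\sigma$.
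\end{proof}

\subsection{Fractional Leibniz Rule}

In this subsection $L$ is any Markov generator, and no gradient is needed. Graphs and fractals are therefore included. We denote by $D_p(\Lambda^s)$ the domain of $\Lambda^s$ in $L^p$.

\begin{theorem}\label{leibniz}
Let $0<s<1$ and $1<p<\infty$ with $sp<2$. If $f,g\in D_p(\Lambda^s)\cap L^\infty$, then $fg\in D_p(\Lambda^s)$ and
\[
\|\Lambda^s(fg)\|_p\leq C_{s,p}\big(\|\Lambda^sf\|_p\|g\|_\infty+\|f\|_\infty\|\Lambda^sg\|_p\big),
\]
where $C_{s,p}$ depends only on $s$ and $p$.
\end{theorem}

We use semigroup paraproducts, as in \cite{BCF,BF}. Their off-diagonal estimates are replaced by the following bound at a single scale. The first step of its proof is a discrete form of Stein's convexity argument \cite{St}; compare \cite{Dun}.

\begin{lemma}\label{single}
Let $T=e^{-rL}$ for some $r>0$, and let $1<q<2$ and $\varepsilon>0$. Suppose that $\gamma\geq0$ and
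\[
\|G\|_\infty\leq1,\quad\|(I-T)G\|_\infty\leq\varepsilon,\quad\|\gamma\|_q\leq1,\quad\|(I-T)\gamma\|_q\leq\varepsilon.
\]
Then $\|(I-T)(G\gamma)\|_q\lesssim\varepsilon+\varepsilon^{1/q}$.
\end{lemma}

\begin{proof}
We add to $M$ one point, at which all functions vanish, and represent $T$ by a probability kernel $T(x,\dd y)$ from $M$ to the enlarged space. The measure $\dd\pi=T(x,\dd y)\dd\mu(x)$ is symmetric on $M\times M$. Write $\partial v=v(y)-v(x)$ and $\bar\gamma=\max\{\gamma(x),\gamma(y)\}$. Then
\[
(I-T)(G\gamma)=G(I-T)\gamma+\gamma(I-T)G-\int\partial G\,\partial\gamma\;T(\cdot,\dd y).
\]
By Jensen's inequality it suffices to show that $\int|\partial G|^q|\partial\gamma|^q\dd\pi\lesssim\varepsilon$.

Taylor's formula for the function $z\mapsto z^q$ gives
\[
Y:=(T-I)\gamma^q+q\gamma^{q-1}(I-T)\gamma\geq\frac{q(q-1)}{2}\int|\partial\gamma|^2\bar\gamma^{q-2}\,T(\cdot,\dd y)\geq0.
\]
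Since $T$ is a contraction on $L^1$, we have $\int Y\dd\mu\leq q\varepsilon$. It follows that
\begin{equation}\label{first}
\int|\partial\gamma|^2\bar\gamma^{q-2}\dd\pi\lesssim\varepsilon,\qquad\|(T-I)\gamma^q\|_1\leq2q\varepsilon.
\end{equation}
Next, using the symmetry of $T$,
\[
\int|\partial G|^2\gamma(x)^q\dd\pi=\int\big[G^2(T-I)\gamma^q+2\gamma^qG(I-T)G\big]\dd\mu\lesssim\varepsilon.
\]
By the symmetry of $\pi$ the same bound holds with $\gamma(y)$ in place of $\gamma(x)$, and hence with $\bar\gamma$. As $|\partial G|\leq2$ and $2q/(2-q)\geq2$, H\"older's inequality and \eqref{first} give
\[
\int|\partial G|^q|\partial\gamma|^q\dd\pi\leq\Big(\int|\partial\gamma|^2\bar\gamma^{q-2}\dd\pi\Big)^{\frac q2}\Big(\int|\partial G|^{\frac{2q}{2-q}}\bar\gamma^q\dd\pi\Big)^{1-\frac q2}\lesssim\varepsilon.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{leibniz}]
Let $F,G$ be the Poisson extensions of $f,g$. Then
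\begin{equation}\label{product}
F_{1/n}G_{1/n}-F_nG_n=\int_{1/n}^n\big(G_t\,Q^1_tf+F_t\,Q^1_tg\big)\frac{\dd t}{t}.
\end{equation}
As $n\to\infty$, the left-hand side converges in $L^p$ to $fg-f_\infty g_\infty$, where $f_\infty$ and $g_\infty$ are bounded elements of $L^p$ fixed by the semigroup. If $v$ is such an element, then $e^{-rL}(v^2)\geq v^2$ by Jensen's inequality, and contractivity on $L^p$ forces equality. By polarization $f_\infty g_\infty$ is also fixed by the semigroup.

The space $D_{p'}(L)$ is a core for $\Lambda^s$ in $L^{p'}$. By duality and by symmetry in $f$ and $g$, it therefore suffices to prove that
\begin{equation}\label{goal}
\int_0^\infty|\langle G_t\,Q^1_tf,\Lambda^sh\rangle|\frac{\dd t}{t}\lesssim\|\Lambda^sf\|_p\|g\|_\infty\|h\|_{p'},\qquad h\in D_{p'}(L).
\end{equation}
We may assume that $\|g\|_\infty=1$. Write $Q^1_tf=t^sP_{t/2}v_t$, where $v_t=(t\Lambda)^{1-s}P_{t/2}\Lambda^sf$. By Theorem \ref{stein}(1), $\|v\|_{p,2}\lesssim\|\Lambda^sf\|_p$. For every $t>0$ the functional calculus gives the absolutely convergent formula
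\[
\Lambda^sh=c_s\int_0^\infty(\tau t)^{-s}\big(I-e^{-\tau^2t^2L}\big)Q^1_{\tau t}h\frac{\dd\tau}{\tau}.
\]
For families $w=(w_t)$ define
\[
(W^\tau w)_t=\big(I-e^{-\tau^2t^2L}\big)\big(G_t\,P_{t/2}w_t\big).
\]
By Theorem \ref{stein}(1) applied to $h$, the left-hand side of \eqref{goal} is at most
\begin{equation}\label{reduce}
c_s\int_0^\infty\!\!\int_0^\infty\tau^{-s}|\langle(W^\tau v)_t,Q^1_{\tau t}h\rangle|\frac{\dd t}{t}\frac{\dd\tau}{\tau}\lesssim\|h\|_{p'}\int_0^\infty\tau^{-s}\|W^\tau v\|_{p,2}\frac{\dd\tau}{\tau}.
\end{equation}

We have two bounds for $W^\tau$. By \eqref{vector},
\begin{equation}\label{uniform}
\|W^\tau w\|_{p_1,q_1}\lesssim\|w\|_{p_1,q_1},\qquad1<p_1,q_1<\infty,\quad\tau>0.
\end{equation}
On the other hand, by \eqref{analytic}, the operators $(I-e^{-\tau^2t^2L})P_t$ and $(I-e^{-\tau^2t^2L})P_{t/2}$ have norm $\lesssim\tau^2$ on every $L^q$, $1\leq q\leq\infty$. For each $t$ we apply Lemma \ref{single} with $G=G_t$ and with $\gamma$ a multiple of $P_{t/2}(w_t)_\pm$. This gives
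\begin{equation}\label{decay}
\|W^\tau w\|_{q,q}\lesssim\tau^{2/q}\|w\|_{q,q},\qquad1<q<2,\quad0<\tau\leq1.
\end{equation}

Since $s<1$ and $sp<2$, we can choose $\omega$ with $\frac s2<\omega<\min\{\frac12,\frac1p\}$. Take $q>1$ close to $1$ and put $\kappa=\omega q$. Then the equations
\[
\frac1p=\frac\kappa q+\frac{1-\kappa}{p_1},\qquad\frac12=\frac\kappa q+\frac{1-\kappa}{q_1}
\]
define exponents $p_1,q_1\in(1,\infty)$. We interpolate between \eqref{uniform} and \eqref{decay} by the Riesz--Thorin theorem for mixed norms \cite{BP}, and use \eqref{uniform} alone for $\tau>1$. The result is
\[
\|W^\tau v\|_{p,2}\lesssim\min\{1,\tau^{2\omega}\}\|v\|_{p,2}.
\]
As $0<s<2\omega$, the last integral in \eqref{reduce} is $\lesssim\|v\|_{p,2}$. This proves \eqref{goal}.
\end{proof}

\begin{remark}
The inequality in Theorem \ref{leibniz} cannot hold for all Markov generators when $sp>2$. Besides the examples in \cite{CR}, this can be seen on three points. Let $M=\{-1,0,1\}$ with $\mu(\{\pm1\})=1$ and $\mu(\{0\})=\varepsilon$, and let $L$ be the generator of the form $\sum_\pm(u(\pm1)-u(0))^2$. The function $f(x)=x$ satisfies $Lf=f$, so $\|\Lambda^sf\|_p\|f\|_\infty=2^{1/p}$. However $f^2-2/(2+\varepsilon)$ is an eigenfunction with eigenvalue $1+2/\varepsilon$. Hence $\|\Lambda^s(f^2)\|_p\gtrsim\varepsilon^{1/p-s/2}$, which tends to infinity as $\varepsilon\to0$.
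\end{remark}

\end{document}
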